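\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\rt}{o}
\newcommand{\en}{\mathcal{W}}
\newcommand{\down}{\mathbf{0}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\df}{\textbf}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcounter{mycount}
\newenvironment{mylist}{\begin{list}{{\rm (\roman{mycount})}}%
{\usecounter{mycount}\itemsep 0pt}}{\end{list}}

\title{Rotor walks on planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a rotor walk, each vertex of a graph sends the walker along its edges
in a fixed cyclic order. We give an exact solution on every planar graph
with clockwise rotors. For any initial rotors, the times at which the
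walker escapes are the marginal costs of an explicit minimum-cost flow
problem. This yields a necessary and sufficient condition for escape to
infinity, and expresses the growth of the visited set as a form of
first-passage percolation. We use it to exhibit independent random rotors
on the triangular lattice for which the visited set has an explicit limit
shape, bounded by two half-ellipses and two segments, with Tracy--Widom
fluctuations of order the cube root of its radius. For trees we address
both open problems of Angel and Holroyd: the escape sequences of any tree
are closed under deleting escapes, and it is NP-complete to recognize those
that arise when all rotors point towards the root.
\end{abstract}

\maketitle

\section{Introduction}

Give each vertex of a graph $G$ a cyclic order on its edges, and a
\df{rotor} pointing along one of them. A particle at $v$ advances the rotor
at $v$ by one place and leaves along the edge it now indicates. The
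resulting trajectory is the \df{rotor walk}, or Eulerian walk \cite{pddk};
see \cite{hlmppw,hp} for background.

Fix a \df{root} $\rt$ of degree $1$, and release particles from $\rt$ one
after another, never resetting the rotors. Each particle either returns to
$\rt$ or \df{escapes}. In an infinite graph this means that it goes to
infinity; in a finite graph it means that it reaches a designated \df{sink}
$s\ne\rt$, where it stops. Let $E_n$ be the number of escapes among the
first $n$ particles, and let
\[
t_j:=\min\{n:E_n=j\}\in\{1,2,\ldots,\infty\}.
\]

Angel and Holroyd \cite{ah} analysed this process on trees. They found a
recursion for $E_n$, and showed that escapes occur precisely along
\emph{live} paths, on which each rotor will send the particle forward
before sending it back. Much less is known on graphs with cycles.
Bou-Rabee and Peres \cite{bp} recently showed that live paths are still
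necessary for escape, and used this to prove recurrence and a shape theorem
for uniformly random rotors on $\Z^2$. But live paths are no longer
sufficient. What replaces them? Can the times $t_j$ be read off from the
initial rotors? What does the visited set look like, and how large are its
fluctuations? We will answer the first two questions for all planar graphs,
and the third for one random model.

Suppose first that $G$ is finite, connected and embedded in the sphere,
with parallel edges allowed but no loops, and that all rotors turn
clockwise. Call $\rt$ and $s$ the \df{terminals}. The \df{pointer} of a
non-terminal vertex is the corner between the edge along which its rotor
points and the next edge clockwise. Paths and cycles will always be
directed and simple. A path or cycle $\gamma$ is \df{live} at a non-terminal
vertex through which it passes if the pointer there lies on its left, and
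\df{dead} otherwise. Thus it is live exactly when the rotor will use the
outgoing edge of $\gamma$ before the incoming one. Let $D(\gamma)$ be the
number of vertices at which $\gamma$ is dead. A \df{trap} is a cycle that is
live at every vertex and has no terminal on it or in the region to its left.

A \df{$j$-family} consists of $j$ paths $\gamma_1,\ldots,\gamma_j$ from
$\rt$ to $s$ and any finite number of traps, repetitions being allowed. If
$m_e$ of its members use the directed edge $e$, its \df{cost} is
\begin{equation}\label{family}
\sum_{i=1}^j D(\gamma_i)\;-\;\#\{\text{traps in the family}\}
\;+\;\sum_e\binom{m_e}{2}.
\end{equation}
Let $W_j$ be the least cost of a $j$-family.

\begin{thm}[Exact solution]\label{main}
For any finite planar graph as above and any initial rotors,
\[
t_j=1+W_j-W_{j-1}\qquad\text{for all }j\ge1.
\]
\end{thm}

For example, let $G$ be a cycle with $\rt$ and $s$ attached on the outside
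at two different vertices, and with all pointers inside. The anticlockwise
cycle is a trap, so $W_0=-1$, while $W_1=0$. Hence $t_1=2$: the first
particle returns, although there is a live path to $s$. The last term of
\eqref{family} is an integer version of the energy of a flow, so
Theorem~\ref{main} may be viewed as Thomson's principle for rotor walk.

Now let $G$ be infinite, connected and locally finite, and embedded in the
plane so that each bounded set meets finitely many vertices and edges. Let
$V_h$ consist of the ball of radius $h$ about $\rt$ and the finite
components of its complement. Identify all other vertices to a sink, delete
loops, and write $W^h_j$ for the least cost in the resulting graph $G^h$.
A trap of $G$ is an anticlockwise cycle that is live at every vertex and
does not enclose $\rt$.

\begin{thm}[Infinite graphs]\label{infinite}
For any such $G$ and any initial rotors the following hold.
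\begin{mylist}
\item We have $t_j=1+\lim_{h\to\infty}(W^h_j-W^h_{j-1})$. In particular,
some particle escapes if and only if $W_1^h-W_0^h$ is bounded.
\item If there are no traps, then $\sum_{i=1}^j(t_i-1)$ is the least cost
\eqref{family} of $j$ infinite paths from $\rt$. The total number of escapes
is the supremum of the number of infinite live paths of which no two share
a directed edge.
\end{mylist}
\end{thm}

Trees have no traps, and for them the last assertion is
\cite[Proposition~8]{ah}. More generally, there are no traps whenever the
rotors form no directed cycle, because the rotors on and inside a trap never
lead out of it.

We turn to the visited set. For a single walk started at an arbitrary
vertex $x$, a \df{circuit} consists of $\deg(x)$ consecutive excursions from
$x$. Let $A_n$ be the set visited during the first $n$ circuits. For
independent uniform rotors on $\Z^2$, the set $A_n/n$ converges to a convex
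body \cite{bp}, which has not been identified. Simulations of Kapri and Dhar
\cite{kd} give a boundary of width about $n^{0.4}$, suggesting the
Kardar--Parisi--Zhang (KPZ) exponent $1/3$. Our next result determines both
the shape and the fluctuations for a different law.

Realize the triangular lattice as $\LL=\{(x,y)\in\Z^2:x+y\text{ even}\}$,
with \df{diagonal} edges $(\pm1,\pm1)$ and \df{vertical} edges $(0,\pm2)$.
Choose the rotors independently by fair coins, pointing in direction
\begin{equation}\label{law}
(-1,1)\text{ or }(0,2)\ \text{ if $x$ is even};\qquad
(1,-1)\text{ or }(0,-2)\ \text{ if $x$ is odd}.
\end{equation}

\begin{thm}[Limit shape and fluctuations]\label{kpz}
The clockwise rotor walk on $\LL$ with initial rotors \eqref{law}, started
at the origin, is almost surely recurrent.
\begin{mylist}
\item Almost surely, $A_n/n$ converges in Hausdorff distance to
\[
\bigl\{(x,y):|x|\le2,\ |y|\le 6+\sqrt{32-8x^2}\,\bigr\}.
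\]
\item Fix $\xi\in(-2,2)$ and let
$Y_n:=\max\{y:(\lfloor\xi n\rfloor,y)\in A_n\}$. Then
\[
\frac{Y_n-\bigl(6+\sqrt{32-8\xi^2}\,\bigr)n}{\sigma\, n^{1/3}}
\]
converges in law to the GUE Tracy--Widom distribution, where
$\sigma=2^{11/6}u^{-1/3}(\sqrt2+3u/2)^{2/3}$ and $u=\sqrt{1-\xi^2/4}$.
\end{mylist}
\end{thm}

To our knowledge, this is the first proof of KPZ fluctuations for the range
of a rotor walk. We stress that the law \eqref{law} is special. For uniform
rotors on $\Z^2$ we obtain an exact variational formula for the growth
(Corollary~\ref{passage}) and a hidden mirror symmetry of the shape
(Corollary~\ref{mirror}), but not the shape itself.

Finally, let $T$ be an infinite locally finite tree with arbitrary cyclic
orders. The \df{escape sequence} $\ee(T,r)$ of a rotor configuration $r$ is
the binary sequence with ones in positions $t_1,t_2,\ldots$. Write $\down$
for the configuration with all rotors pointing towards $\rt$. Angel and
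Holroyd \cite{ah} posed two problems: to decide whether escapes can always
be deleted from an escape sequence, and to characterize the sequences
$\ee(T,\down)$.

\begin{thm}[Deleting escapes]\label{closed}
If $\ee$ is an escape sequence for $T$, then so is every binary sequence
$\ee'$ with $\ee'\le\ee$ termwise.
\end{thm}

Proposition~\ref{greedy} below describes $\ee(T,\down)$ by a greedy rule.
The next result shows that the set of these sequences has no efficiently
checkable characterization, unless $\mathrm P=\mathrm{NP}$.

\begin{thm}[Hardness]\label{hard}
It is NP-complete to decide whether a given finite binary word, followed by
zeros, equals $\ee(T,\down)$ for some tree $T$.
\end{thm}

\subsection*{Further Remarks}

The closest earlier result to Theorem~\ref{main} is an inequality of
Bou-Rabee and Peres \cite{bp}, valid on all graphs: if a vertex is reached
within $n$ circuits, then some path to it is dead at no more than $n-1$
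vertices. They also introduced the passage time used in
Section~\ref{s:infinite}. Theorem~\ref{main} shows that in the planar case
traps account for the whole difference between the two sides. On trees it
is a closed form of the explosion formula of \cite{ah}, which builds on work
of Landau and Levine \cite{ll}. Theorem~\ref{closed} for the binary tree is
due to \cite{ll}.

Planarity is known to be special for rotor walks. The role of clockwise
contours of rotors was observed in \cite{pps}; see also \cite{hlmppw}. Chan,
Church and Grochow \cite{ccg} proved that the rotor-routing action on
spanning trees is independent of the sink exactly for planar graphs, and
Baker and Wang \cite{bw} related this action to planar duality. Our use of
pointers as chips on the faces is in the spirit of these works.

The greedy rule for the configuration $\down$ is Bhargava's $p$-ordering
\cite{bhargava}, which Amini \cite{amini} extended to general trees and
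related to random walk. The analysis behind Theorem~\ref{kpz} ends in the
corner growth model, for which we quote results of Jockusch, Propp and Shor
\cite{jps} and Johansson \cite{joh}.

The main tool is a system of edge costs whose sum along any path between
the terminals counts its dead vertices (Section~\ref{s:costs}). Running the
walk adds the walk's own flow to these costs, which merely translates a
quadratic energy. This gives Theorem~\ref{main} (Section~\ref{s:flows}). The
applications are in Sections~\ref{s:infinite}--\ref{s:trees}.

\section{Edge costs}\label{s:costs}

In this section we show that counting dead vertices is a linear operation.
Let $G$ be finite, connected and embedded in the sphere, with two distinct
terminals $\rt,s$. For the moment these may have any degrees; pointers,
traps and $W_j$ are defined as before. Write $\bar e$ for the reversal of a
directed edge $e$. For a function $c$ on directed edges, let $c(\gamma)$ be
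its sum along $\gamma$.

For a face $F$, let $\partial F$ be its boundary walk with $F$ on the left,
let $\deg F$ be the length of this walk, and let $p(F)$ be the number of
pointers in $F$. Call a real function $c$ \df{balanced} if
\begin{equation}\label{balanced}
c(e)+c(\bar e)=1\quad\text{and}\quad c(\partial F)=\deg F-p(F)-1
\end{equation}
for every edge $e$ and face $F$.

\begin{lemma}[Linearity]\label{linear}
Balanced functions exist, and any balanced $c$ has the following properties.
\begin{mylist}
\item For every cycle $\zeta$ we have $c(\zeta)=D(\zeta)+N(\zeta)-1$, where
$N(\zeta)$ is the number of terminals on $\zeta$ or to its left.
\item The difference $c(\gamma)-D(\gamma)$ is the same for all paths
$\gamma$ from $\rt$ to $s$.
\end{mylist}
\end{lemma}

\begin{proof}
For existence we need an antisymmetric function $c-\frac12$ whose sum around
each face is $\frac12\deg F-p(F)-1$. There is one pointer for each
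non-terminal vertex, so these numbers add up to zero by Euler's formula.
The equations can therefore be solved along a spanning tree of the dual
graph. The same count shows that the equation for any one face follows from
the others.

For (i), suppose that the open disc to the left of $\zeta$ contains $n_0$
vertices, $n_1$ edges and $n_2$ faces, so that $n_0-n_1+n_2=1$. Let $P$ be
the number of pointers in it. Summing \eqref{balanced} over its faces gives
\[
c(\zeta)+n_1=2n_1+|\zeta|-P-n_2,
\]
so $c(\zeta)=|\zeta|+n_0-P-1$. Of the $|\zeta|+n_0$ vertices in the closed
disc, all contribute to $P$ except the $N(\zeta)$ terminals and the
$D(\zeta)$ dead vertices. This proves (i).

For (ii), first suppose that $\gamma$ and $\gamma'$ are disjoint apart from
their ends. Follow $\gamma$ and return along $\gamma'$. The reversal of
$\gamma'$ has cost $|\gamma'|-c(\gamma')$ and has $|\gamma'|-1-D(\gamma')$
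dead vertices. The resulting cycle contains both terminals, so (i) gives
\[
c(\gamma)+|\gamma'|-c(\gamma')=D(\gamma)+|\gamma'|-1-D(\gamma')+1,
\]
as required.

In general, pass to the $k$-fold cyclic cover of the sphere branched at
$\rt$ and $s$. This is again a sphere, and each face lifts to $k$ copies of
itself. Hence the lifts of $G$, the pointers and $c$ satisfy
\eqref{balanced}. Lifting a path changes neither $c$ nor $D$. In the
infinite cyclic cover, lifts of the interiors of $\gamma$ and $\gamma'$
contain finitely many vertices and edges, so they become disjoint after any
sufficiently large deck translation of one of them. Thus for $k$ large the
two paths have lifts that are disjoint apart from their ends, and the first
case applies.
\end{proof}

By (i), a cycle has negative cost if and only if it is a trap, and then its
cost is $-1$.

Now assume that $\rt$ has degree $1$, and let $e_\rt$ be the edge directed
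out of it. A \df{cost function} for the configuration $r$ is a function $c$
that satisfies $c(e)+c(\bar e)=1$, property (i) above, and
$c(\gamma)=D(\gamma)$ for every path from $\rt$ to $s$. We obtain one from
any balanced function by changing $c(e_\rt)$ and $c(\bar e_\rt)$ by opposite
amounts.

\begin{lemma}[One step]\label{step}
Let $c$ be a cost function, and let a non-terminal vertex $v$ send a
particle along $e$. Adding $1$ to $c(e)$ and subtracting $1$ from
$c(\bar e)$ gives a cost function for the new configuration.
\end{lemma}

\begin{proof}
The pointer at $v$ moves clockwise across $e$. If a path or cycle uses $e$,
the pointer moves from its left to its right, so $D$ increases by $1$. If it
uses $\bar e$, the pointer moves from its right to its left, so $D$
decreases by $1$. Otherwise $D$ is unchanged.
\end{proof}

\section{Flows of least energy}\label{s:flows}

In this section we prove Theorem~\ref{main}. A \df{flow} is an antisymmetric
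integer function $\theta$ on directed edges with zero divergence at every
non-terminal vertex. Its \df{strength} is $\str\theta:=\theta(e_\rt)$. Given
a cost function $c$, define the \df{energy}
\[
\en_c(\theta):=\sum_{e:\,\theta(e)>0}
\Bigl[\binom{\theta(e)}2+c(e)\theta(e)\Bigr]
=\tfrac12\langle\theta,\theta\rangle+\langle c-\tfrac12,\theta\rangle .
\]
Here $\langle\cdot,\cdot\rangle$ is the usual inner product of antisymmetric
functions, with one term for each undirected edge. For $j\in\Z$, let
$M_j(c)$ be the least energy of a flow of strength $j$.

\begin{lemma}\label{bounds}
For any cost function $c$ we have $M_j(c)=W_j$ for all $j\ge0$. Moreover,
\begin{equation}\label{two}
M_1(c)\ge M_0(c)+\min_\gamma D(\gamma),\qquad M_{-1}(c)\ge M_0(c)+1,
\end{equation}
where the minimum is over paths from $\rt$ to $s$.
\end{lemma}

\begin{proof}
The cost of a $j$-family equals $\sum_e[\binom{m_e}2+c(e)m_e]$. If $m_e$ and
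$m_{\bar e}$ are both positive, reducing both by $1$ decreases this sum,
because $c(e)+c(\bar e)=1$. So the cost is at least the energy of the flow
$e\mapsto m_e-m_{\bar e}$, and $W_j\ge M_j(c)$.

Conversely, a flow $\theta$ of strength $j\ge0$ is a sum of $j$ paths from
$\rt$ to $s$ and some cycles, all using only edges with $\theta(e)>0$.
Cycles other than traps have non-negative cost. Discarding them leaves a
$j$-family of cost at most $\en_c(\theta)$.

In the same way, a flow of strength $1$ is the sum of a path $\gamma$ from
$\rt$ to $s$ and a flow $\theta_0$ of strength $0$, with
$\langle\gamma,\theta_0\rangle\ge0$. Its energy is
\[
c(\gamma)+\en_c(\theta_0)+\langle\gamma,\theta_0\rangle
\ge D(\gamma)+M_0(c).
\]
For strength $-1$ the path is the reversal of such a $\gamma$, and its cost
is $|\gamma|-D(\gamma)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $c$ be a cost function for the initial rotors, and run $n$ particles.
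Let $\theta(e)$ be the number of their steps along $e$ minus the number
along $\bar e$. Then $\theta$ is a flow of strength $E_n$. Every step moves
a pointer, except for the $n$ steps out of $\rt$. By Lemma~\ref{step}, a
cost function for the final rotors is therefore
\[
c':=c+\theta-n\chi,
\]
where $\chi$ equals $1$ on $e_\rt$, equals $-1$ on $\bar e_\rt$, and
vanishes elsewhere. Completing the square, for every flow $\phi$ we get
\[
\en_{c'}(\phi)=\en_c(\phi+\theta)-\en_c(\theta)-n\str\phi .
\]
Minimizing over $\phi$ of strength $k$ gives
\[
M_k(c')=M_{k+E_n}(c)-\en_c(\theta)-nk .
\]
Now apply \eqref{two} to $c'$. We obtain
\begin{equation}\label{sandwich}
M_{E_n}(c)-M_{E_n-1}(c)+1\;\le\; n\;\le\; M_{E_n+1}(c)-M_{E_n}(c).
\end{equation}
The right inequality shows that $E_n\to\infty$, so each $t_j$ is finite.
Take $n=t_j$ in the left inequality and $n=t_j-1$ in the right one. Together
they give $M_j(c)-M_{j-1}(c)=t_j-1$, and Lemma~\ref{bounds} completes the
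proof.
\end{proof}

\section{Infinite graphs and passage times}\label{s:infinite}

We will use the following truncation result: for each $n$, the number of
escapes $E_n$ in $G^h$ decreases to its value in $G$ as $h\to\infty$. For
balls this is \cite[Lemmas~18,~19]{hp}; see also \cite[Lemma~9]{ah}. It
extends to the sets $V_h$ because each lies between two balls, and by the
Abelian property \cite{hlmppw}, enlarging the set cannot increase $E_n$.

\begin{proof}[Proof of Theorem~\ref{infinite}]
Every vertex outside $V_h$ belongs to an infinite component of the
complement, and so lies in the unbounded face of the subgraph induced by
$V_h$. Placing the sink in that face embeds $G^h$ in the sphere with the
same cyclic orders. Part (i) now follows from Theorem~\ref{main} and
truncation.

Every trap of $G^h$ is a trap of $G$. So if $G$ has no traps, then $W_0^h=0$
and $\sum_{i\le j}(t_i-1)=\lim_h W^h_j$. Let $W_j$ be the least cost of $j$
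infinite paths from $\rt$. Stopping the paths when they leave $V_h$ shows
that $W^h_j\le W_j$. Conversely, along a subsequence the optimal families in
$G^h$ converge locally to $j$ infinite paths. All terms of the cost are
non-negative, so these paths have cost at most $\lim_h W_j^h$. Hence
$\lim_hW_j^h=W_j$.

It follows that there are at least $j$ escapes if and only if $W_j<\infty$.
A family of finite cost has live tails that share no directed edge.
Conversely, given $j$ such live paths, joining $\rt$ to a tail of each gives
a family of finite cost.
\end{proof}

For distinct vertices $x,y$, let $\tau(x,y)$ be the index of the circuit
during which the walk started at $x$ first visits $y$. This is the passage
time of \cite{bp}.

\begin{cor}[Passage time]\label{passage}
In a finite planar graph, $\tau(x,y)=1+W_1-W_0$, where the costs are
computed with terminals $x$ and $y$.
\end{cor}

\begin{proof}
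Attach a new root $\rt$ to $x$ in the corner of its pointer, let the rotor
at $x$ point to $\rt$, and take $s=y$. Particle $n$ then performs the $n$th
circuit, so $\tau(x,y)=t_1$. Every path from $\rt$ is live at $x$. A cycle
that is live at $x$ has $\rt$ on its left, and a cycle avoiding $x$ has $x$
and $\rt$ on the same side. So $W_0$ and $W_1$ are the same for the
terminals $\rt,y$ as for $x,y$.
\end{proof}

For a recurrent walk on an infinite graph, $\tau(x,y)$ equals its value in
every sufficiently large finite subgraph. The clockwise rule has no mirror
symmetry, but the formula does.

\begin{cor}[Mirror symmetry]\label{mirror}
For independent uniform clockwise rotors on $\Z^2$, the limit shape is
invariant under all eight symmetries of the square.
\end{cor}

\begin{proof}
Let $z\mapsto z^*$ be a reflection of $\Z^2$ fixing the origin. Reflect the
pointers, and both reflect and reverse all paths and cycles. This preserves
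left and right. By Corollary~\ref{passage} in large boxes, and recurrence
\cite{bp}, $\tau(0,z)$ equals $\tau(z^*,0)$ for the reflected pointers. Thus
$\tau(0,z)$ and $\tau(0,-z^*)$ have the same law. By \cite{bp}, the shape is
the unit ball of the deterministic limit $\lim_n\tau(0,nz)/n$. The four
reflections $z\mapsto-z^*$ generate the symmetries of the square.
\end{proof}

\section{A solvable walk on the triangular lattice}\label{s:kpz}

In this section we prove Theorem~\ref{kpz}. Under \eqref{law}, each vertical
edge is associated with one vertex: its lower end in even columns, and its
upper end in odd columns. The pointer of that vertex lies in one of the two
triangles bordering the edge. Let $\beta=1$ if it is the eastern one and
$\beta=0$ otherwise. These are independent fair bits, one for each vertical
edge. Define
\[
c(e):=\begin{cases}
1/2,&e\text{ diagonal};\\
\beta,&e\text{ vertical and upward};\\
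1-\beta,&e\text{ vertical and downward}.
\end{cases}
\]
Each triangle $F$ has exactly one vertical side, and by inspection
\begin{equation}\label{tri}
c(\partial F)=2-\#\{\text{pointers in }F\}.
\end{equation}
Let $H(v)$ be the least value of $c(\gamma)$ over paths from $0$ to $v$. We
first compute $H$, and then compare it with the walk.

Let $\omega(i,j)$, for $i,j\ge1$, be independent with
$\P(\omega=k)=2^{-k-1}$ for $k\ge0$. Define the last-passage times
\[
L(i,j):=\max\{L(i-1,j),L(i,j-1)\}+\omega(i,j),
\qquad L(i,0)=L(0,j)=0.
\]

\begin{lemma}[Corner growth]\label{corner}
We have $H(x,y)=|x|/2$ for $|y|\le|x|$. For $y\ge|x|$, the function $H(x,y)$
increases with $y$ in steps of $0$ or $1$. The variables $\omega$ can be
chosen so that, for $i,j\ge1$, it first equals $(i+j)/2$ in column $x=i-j$
at height
\begin{equation}\label{rise}
y=i+j+2L(i,j).
\end{equation}
The lower half-plane has the same law as the upper one.
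\end{lemma}

\begin{proof}
Put $\tilde H(x,y)=|x|/2$ for $|y|\le|x|$. For $y>|x|$, let $\beta$ be the
bit of the vertical edge below $(x,y)$, and define
\[
\tilde H(x,y)=\begin{cases}
\tilde H(x,y-2)+\beta,&\text{if both }\tilde H(x\pm1,y-1)>\tilde H(x,y-2);\\
\tilde H(x,y-2),&\text{otherwise}.
\end{cases}
\]
For $y<-|x|$ use the reflected rule, with $1-\beta$ in place of $\beta$. By
induction, $\tilde H$ changes by exactly $\pm1/2$ across each diagonal edge.
Hence its increment along any directed edge $e$ is at most $c(e)$, and so
$\tilde H\le H$. Equality holds on some edge into $(x,y)$ from below when
$y>|x|$: the vertical edge in the first case of the definition, and a
diagonal edge in the second. The same holds from above when $y<-|x|$. Points
with $|y|\le|x|$ are reached by $|x|$ diagonal steps. Thus $\tilde H=H$.

Let $g(i,j)$ be the height at which column $i-j$ rises to $(i+j)/2$, and put
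$g(i,0)=i$ and $g(0,j)=j$. This rise becomes possible once both adjacent
columns have reached $(i+j-1)/2$, that is, at height
$\max\{g(i-1,j),g(i,j-1)\}+1$. It then occurs at the first edge with
$\beta=1$. The numbers $\omega(i,j)$ of failed attempts use fresh bits, so
they are independent with the stated law. Therefore
\[
g(i,j)=\max\{g(i-1,j),g(i,j-1)\}+1+2\omega(i,j),
\]
whose solution is \eqref{rise}.
\end{proof}

In particular, the sets $\{H\le n\}$ are almost surely finite.

\begin{prop}[Comparison]\label{compare}
There is an absolute constant $C$ such that almost surely every circuit is
completed, and
\[
\{H\le n-C\}\subseteq A_n\subseteq\{H\le n+C\}\qquad\text{for all }n.
\]
\end{prop}

\begin{proof}
We write $C$ and $O(1)$ for absolute constants, which may change from line
to line. Let $G_R$ be the subgraph induced by $\{|x|+|y|\le R\}$, for even
$R\ge2$. Its bounded faces are triangles of $\LL$. Fix $v\ne0$ in $G_R$,
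take $0$ and $v$ as terminals, and let $\tau_R(v)$ be the passage time from
$0$ to $v$ in $G_R$.

The terminals have lost their pointers, so $c$ needs a correction. For
$z\in\{0,v\}$, choose a point $q_z$ of non-integer height inside the
triangle of $\LL$ that contained the pointer of $z$. Let $w_z(e)$ be $1$ or
$-1$ if $e$ crosses the horizontal ray to the right of $q_z$ upwards or
downwards respectively, and $0$ otherwise. On a cycle, $w_z$ sums to the
winding number about $q_z$. By \eqref{tri}, the function
\[
c':=c+w_0+w_v
\]
satisfies \eqref{balanced} on every triangle of $G_R$. It therefore does so
on the outer face as well, and is balanced.

There is a path from $0$ to $v$ in $G_R$ made of at most two straight
diagonal runs. Along each run the pointers alternate between left and right,
and each run crosses each ray at most once. So $c'-D=O(1)$ on this path. By
Lemma~\ref{linear}(ii), for every path $\gamma$ from $0$ to $v$ in $G_R$,
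\begin{equation}\label{dead}
D(\gamma)=c(\gamma)+w_0(\gamma)+w_v(\gamma)+O(1).
\end{equation}

We next show that winding is expensive:
\begin{equation}\label{wind}
c(\gamma)\ge H(v)+2|w_z(\gamma)|-C,\qquad z\in\{0,v\}.
\end{equation}
Take $z=0$ and suppose that $k:=|w_0(\gamma)|\ge1$. The argument of
$\gamma-q_0$ passes through $m:=2k-1$ consecutive multiples of $\pi$. Thus
$\gamma$ meets the horizontal line through $q_0$ successively at $m$ points,
on alternate sides of $q_0$. Let their distances from $q_0$ be
$x_1,\ldots,x_m$. The points lie on distinct edges, so all but a bounded
number of the $x_i$ are at least $2$. Let $v'$ be the vertex of $\gamma$
just after the last of these points. Since $c\ge0$, the cost of $\gamma$ up
to $v'$ is at least half the horizontal distance travelled, and hence at
least
\[
\tfrac12\sum_{i<m}(x_i+x_{i+1})\ge\tfrac12x_m+m-C.
\]
On the other hand, $v'$ is within bounded distance of the horizontal axis,
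so a path of diagonals from $0$ to $v'$ costs at most $x_m/2+C$. Making this
replacement proves \eqref{wind} for $z=0$. For $z=v$, replace instead the
part of $\gamma$ that starts just before the first of the $m$ points.

Averaging the two cases of \eqref{wind} and using \eqref{dead} gives
$D(\gamma)\ge H(v)-C$ for every $\gamma$. If $c(\gamma)=H(v)$, then both
windings are bounded by \eqref{wind}, and $D(\gamma)\le H(v)+C$.

Now consider traps, which are the cycles with $c'=-1$. Every cycle has at
least two diagonal edges, so it has $c\ge1$. A trap must therefore have
exactly two diagonal edges, and wind clockwise around both $q_0$ and $q_v$.
It then lies in two adjacent columns, and uses the vertical side of the
triangle containing $q_0$ in a fixed direction. So any $k$ traps cost at
least $\binom k2-k\ge-1$, and $W_0\ge-1$. Together with \eqref{two} and the
trivial bound $W_1\le\min_\gamma D(\gamma)$, this gives
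\[
\min_\gamma D(\gamma)\le W_1-W_0\le\min_\gamma D(\gamma)+1 .
\]
By Corollary~\ref{passage}, we conclude that $\tau_R(v)\ge H(v)-C$ for all
$v\neq0$ in $G_R$, and that $\tau_R(v)\le H(v)+C$ whenever $G_R$ contains a
path attaining $H(v)$.

Finally, fix $n$, and take $R$ so large that $G_R$ contains the finite set
$\{H\le n+C\}$ and all its neighbours. An optimal path to a point of this
set stays in the set. During its first $n$ circuits the walk on $G_R$ stays
in the set too, so it coincides with the walk on $\LL$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kpz}]
Recurrence follows from Proposition~\ref{compare}. We use two known results
about $L$; see \cite{jps} and \cite[Theorems~1.1 and~1.2]{joh}, with
$q=1/2$. First, for $a,a'>0$, almost surely
\begin{equation}\label{lln}
n^{-1}L(\lfloor an\rfloor,\lfloor a'n\rfloor)\to
\ell(a,a'):=a+a'+2\sqrt{2aa'} .
\end{equation}
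Second, for $\lambda\ge1$, as $N\to\infty$ the variable
\begin{equation}\label{tw}
\frac{L(\lfloor\lambda N\rfloor,N)-\ell(\lambda,1)N}{\kappa(\lambda)N^{1/3}}
\end{equation}
converges in law to the GUE Tracy--Widom distribution, where
\[
\kappa(\lambda)=2^{5/6}\lambda^{-1/6}
\bigl(\sqrt\lambda+\sqrt{1/2}\,\bigr)^{2/3}
\bigl(1+\sqrt{\lambda/2}\,\bigr)^{2/3}.
\]

By Lemma~\ref{corner} and Proposition~\ref{compare}, the top of $A_n$ in
column $x$ lies between two quantities of the form
\begin{equation}\label{top}
2n+2L\bigl(n+\tfrac x2+O(1),\;n-\tfrac x2+O(1)\bigr)+O(1),
\end{equation}
and the column is filled from the axis up to the smaller one. The same holds
below the axis, and $A_n$ contains no point with $|x|>2n+O(1)$. We have
\[
2+2\ell(1+\xi/2,1-\xi/2)=6+\sqrt{32-8\xi^2}.
\]
Part (i) follows from \eqref{lln} for rational $a,a'$, since $L$ is monotone
in each argument and $\ell$ is continuous.

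For (ii), since $L$ is symmetric in law we may assume that $\xi\ge0$. Put
$\lambda=(2+\xi)/(2-\xi)$. By \eqref{top} and monotonicity, $Y_n$ lies
between two quantities $2n+2L(\lfloor\lambda N\rfloor,N)+O(1)$ with
$N=(1-\xi/2)n+O(1)$, the constants now depending on $\xi$. By \eqref{tw},
both have the claimed limit law, with
$\sigma=2\kappa(\lambda)(1-\xi/2)^{1/3}$. This simplifies to the stated
value.
\end{proof}

\section{Escape sequences on trees}\label{s:trees}

In this section we prove Theorems~\ref{closed} and~\ref{hard}. Any locally
finite tree can be embedded in the plane with prescribed clockwise orders,
so Theorem~\ref{infinite}(ii) applies. We follow the notation of \cite{ah}.
A vertex $v\ne\rt$ has parent $v^{(0)}$ and children
$v^{(1)},\ldots,v^{(b(v))}$ in cyclic order, and its rotor points to
$v^{(r(v))}$. An \df{end} is an infinite path from $\rt$. An end that goes
from $v$ to $v^{(k)}$ is dead at $v$ exactly when $k\le r(v)$. Let
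$|\eta\wedge\eta'|$ be the number of edges common to the ends $\eta$ and
$\eta'$.

\begin{prop}[Greedy rule]\label{greedy}
Choose ends $\eta_1,\eta_2,\ldots$ successively, with $\eta_j$ minimizing
\[
f_j(\eta):=D(\eta)+\sum_{i<j}|\eta\wedge\eta_i|,
\]
and stop if the minimum is infinite. However ties are broken, at each step
we have $t_j=1+\min_\eta f_j(\eta)$.
\end{prop}

\begin{proof}
Let $W_j$ be the least cost of $j$ ends. Suppose inductively that
$\eta_1,\ldots,\eta_{j-1}$ attain $W_{j-1}<\infty$, and let $m_e$ count
those that use $e$. Clearly $W_j\le W_{j-1}+\min f_j$.

Conversely, suppose that $W_j$ is finite and is attained by a family with
counts $m'_e$. The cost of a family depends only on its counts. The
difference $m'-m$ is conserved at each non-root vertex and equals $1$ on
$e_\rt$, so it is positive all along some end $\eta$. Subtracting $\eta$
from $m'$ leaves the counts of $j-1$ ends, and reduces the cost by
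\[
D(\eta)+\sum_{e\in\eta}(m'_e-1)\ge f_j(\eta).
\]
Hence $W_j=W_{j-1}+\min f_j$. Now apply Theorem~\ref{infinite}(ii).
\end{proof}

For $r=\down$ we have $D\equiv0$. If $T$ is the tree of residues of an
infinite set $S$ of integers modulo the powers of a prime $p$, with a root
edge added, then $t_j-j$ is therefore the exponent of $p$ in Bhargava's
factorial $(j-1)!_S$ \cite{bhargava}.

\begin{lemma}[Delays]\label{delay}
Given a configuration $r$ and a finite or infinite sequence of non-root
vertices $v_1,v_2,\ldots$, there is a configuration whose dead counts are
\[
D'(\eta)=D(\eta)+\#\{k:v_k\in\eta\}\qquad\text{for every end }\eta .
\]
\end{lemma}

\begin{proof}
First consider a single vertex $v$. Let $U$ be the set of vertices reachable
from $v$ by zero or more steps of the form $u\to u^{(k)}$ with
$1\le k\le r(u)$. Raise $r(u)$ to $b(u)$ for all $u\in U$. Ends that avoid
$v$ are unaffected. An end that enters $U$ and never leaves has
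$D=D'=\infty$. Any other end through $v$ was live at its last vertex in $U$
and dead at the earlier ones. It is now dead at all of them, so $D'=D+1$.

Apply this to $v_1,v_2,\ldots$ in turn. The configurations increase to a
limit, and the formula follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
Let $\eta_1,\eta_2,\ldots$ be greedy ends for a configuration realizing
$\ee$, and let $J$ be the set of $j$ for which the escape at time $t_j$ is
to be kept. We will charge each deleted escape in advance to the ends that
would have felt it.

For a deleted index $i$, let $S_i$ be the union of the ends $\eta_j$ with
$j\in J$ and $j<i$. For each non-root vertex $v$ of $\eta_i$, list the
vertices outside $S_i$ that are closest to the root among $v$ and its
descendants, in the sense of having no ancestor with the same property. An
end through $v$ contains exactly one of these vertices, unless it is one of
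the finitely many ends forming $S_i$, in which case it contains none. Apply
Lemma~\ref{delay} to all the lists together. The new configuration has
\[
D'(\eta_j)=D(\eta_j)+\sum_{i\notin J,\ i<j}|\eta_j\wedge\eta_i|
\qquad\text{for }j\in J,
\]
and $D'(\eta)=D(\eta)+\sum_{i\notin J}|\eta\wedge\eta_i|$ for all other
ends.

Run the greedy rule for this configuration. Let $j\in J$, and suppose that
the ends chosen so far are the $\eta_i$ with $i\in J$ and $i<j$. Every end
$\eta$ then has cost at least $f_j(\eta)$, with equality for $\eta=\eta_j$.
So we may choose $\eta_j$, and the next escape occurs at time $t_j$. If $J$
is finite, then once it is exhausted every end has cost at least
$\sup_jt_j-1=\infty$. Thus the new escape sequence is $\ee'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hard}]
If $T$ realizes the word, then so does the union of its greedy ends. Their
number and their pairwise overlaps are at most the length of the word. This
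gives a certificate of polynomial size, which can be checked by
Proposition~\ref{greedy}.

For hardness we need two facts about the configuration $\down$. For any tree
put $u_k:=t_{k+1}-1$, so that $u_0=0$ and $u_k>0$ for $k\ge1$. First,
\begin{equation}\label{super}
u_{k+l}\ge u_k+u_l .
\end{equation}
Indeed, exactly $k$ of the first $u_k$ particles escape. No configuration
produces escapes faster than $\down$ \cite[Theorem~2(i)]{ah}, so the next
$l+1$ escapes need at least $u_l+1$ further particles.

Second, let $v$ be the child of $\rt$, and consider the \df{branches} rooted
at $v$, one for each child of $v$. The multiset of finite values $t_j-j$ for
$T$ is the union of the multisets of finite values $u_k$ for its infinite
branches. This follows from Proposition~\ref{greedy}, since the edge $e_\rt$
contributes $j-1$ to $f_j$ for every end.

The following problem, numerical matching with target sums, is NP-complete
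even when its input is written in unary \cite[Problem SP17]{gj}. Given
positive integers $x_i,y_i,z_i$ for $1\le i\le m$, with
$\sum_i(x_i+y_i)=\sum_i z_i$, can the three lists be reordered so that
$x_i+y_i=z_i$ for all $i$? Take an integer $M$ just above twice the largest
of these numbers, and put
\[
X_i=2M+x_i,\qquad Y_i=5M+y_i,\qquad Z_i=7M+z_i.
\]
Form the word with $4m$ ones for which the numbers $t_j-j$ are, in
increasing order, $m$ zeros and all the $X_i,Y_i,Z_i$. It has polynomial
length.

Suppose that a tree realizes this word. It has exactly $m$ infinite
branches, since each contributes one zero. All positive values lie strictly
between $2M$ and $8M$. By \eqref{super}, each branch contributes at most
three of them, and hence exactly three. In each branch $u_3\ge3u_1>6M$ and
$u_2\ge2u_1>4M$. So the values $u_3$ are the $Z_i$, the values $u_2$ are the
$Y_i$, and the values $u_1$ are the $X_i$. Now $u_3\ge u_1+u_2$ in each
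branch, and the totals of the two sides agree. Equality therefore holds
throughout, which gives a matching.

Conversely, suppose that $X_i+Y_i=Z_i$ for all $i$. Let the $i$th branch be
a path of $X_i$ edges that forks into two paths of $Y_i-2X_i>0$ edges, each
of which forks into two infinite paths. By Proposition~\ref{greedy}, its
finite values $u_k$ are $0,X_i,Y_i,X_i+Y_i$. These branches realize the
word.
\end{proof}

\section*{Open Problems}

\begin{mylist}
\item For uniform rotors on $\Z^2$, does the passage time of
Corollary~\ref{passage} have fluctuations of order $n^{1/3}$ at distance
$n$? Is its limit shape a disc?
\item Our method depends on planarity. Is there a useful substitute for
Theorem~\ref{main} on $\Z^3$, where the walk with uniform rotors is expected
to be transient?
\item Does Theorem~\ref{closed} hold for every infinite planar graph with
clockwise rotors?
\end{mylist}

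\end{document}
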